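\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}\sf
{\Large $BV$ and $L^1$ estimates for time-discrete approximations}\vskip.2cm
{\Large of hyperbolic systems in 1D}\vskip.25cm
Claude. Autonomous unpublished manuscript
\end{center}
\vskip.5cm

\begin{quote}\footnotesize
{\sf Abstract.}
For a strictly hyperbolic system
\[
\partial_tu+\partial_xf(u)=0,
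\]
we study dissipative approximations in which time is discrete and space is continuous. For data of small total variation, we prove $BV$ and $L^1$-stability bounds independent of the time step, and convergence to the vanishing viscosity semigroup. Neither genuine nonlinearity nor an entropy is assumed. The results cover the backward Euler method and periodic mollification, and so answer two questions recorded by Bressan. The proof splits the linearized scheme into diffusion waves, by means of the total projections of an operator whose eigenvalues include the speeds of travelling waves.
\end{quote}

\tableofcontents

\section{Introduction}

Let $f$ be a smooth map from a neighbourhood of $0\in\R^n$ to $\R^n$, and consider the Cauchy problem
\begin{equation}\label{eq:cl}
\partial_tu+\partial_xf(u)=0,\qquad u(0,x)=\bar u(x).
\end{equation}
Two classical approximations of \eqref{eq:cl} discretize time alone. The \emph{backward Euler method} with step $\varepsilon$ is
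\begin{equation}\label{eq:BE}
u(t+\varepsilon)+\varepsilon\,\partial_xf(u(t+\varepsilon))=u(t).
\end{equation}
In the method of \emph{periodic mollification}, one solves \eqref{eq:cl} classically between the times $m\varepsilon$, $m=0,1,\dots$, and prevents shocks by restarting from
\begin{equation}\label{eq:PM}
u(m\varepsilon)=\varrho_\varepsilon*u(m\varepsilon-),\qquad \varrho_\varepsilon(x)=\varepsilon^{-1}\varrho(x/\varepsilon).
\end{equation}

For $n=1$ both methods converge. In particular, \eqref{eq:BE} is the basis of the construction of entropy solutions in \cite{Cr}, through the exponential formula of \cite{CL}. That argument rests on $L^1$-contraction, which fails for systems. In \cite{Bi1}, stability and convergence of \eqref{eq:BE} are proved for systems whose rarefaction curves are straight lines. In \cite{DST}, the equations of one-dimensional elastodynamics are treated by compensated compactness. More recently, \cite{CZ} constructs the iterates of \eqref{eq:BE} for fixed $\varepsilon$, together with travelling profiles for weak genuinely nonlinear shocks.

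For general systems and small $BV$ data, uniform bounds are known for several approximations that are continuous in time: artificial viscosity \cite{BB} (see \cite{HJ} for a class of nonlinear viscosities), the semidiscrete upwind scheme \cite{Bi2}, and Jin--Xin relaxation \cite{Bi3}. When both variables are discrete, such bounds can fail, as \cite{BJB} shows for the Godunov scheme. The remaining case, discrete time with continuous space, appears in the survey \cite[Section 3, items 7 and 8]{Br}. There, uniform $BV$ bounds and convergence to a unique limit are stated as open for \eqref{eq:BE} and for \eqref{eq:PM}.

We settle both questions with one theorem. After rescaling to $\varepsilon=1$, each method is the iteration of a map $\cS$. We make the following assumptions on $f$ and $\cS$, where $\theta>0$ is a constant and $\beta(x):=e^{-\theta|x|}$.

\smallskip
{\it {\bf Condition A.} {\sl [Strict hyperbolicity]} The matrix $Df(0)$ has real eigenvalues $c_1<\dots<c_n$.}
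\smallskip

We choose coordinates in which $Df(0)=\Lambda:=\operatorname{diag}(c_1,\dots,c_n)$, with basis $\be_1,\dots,\be_n$.

\smallskip
{\it {\bf Condition B.} {\sl [Conservation]} One has $\cS u=u-\partial_x\Phi(u)$, where $\cS$ and $\Phi$ are $C^1$ maps from a ball about $0$ in $L^\infty(\R;\R^n)$ to $L^\infty(\R;\R^n)$. Both commute with all translations, and $\Phi(u)=f(u)$ for constant $u$.}

\smallskip
{\it {\bf Condition C.} {\sl [Locality]} The derivatives $G_u:=D\cS(u)$ and $F_u:=D\Phi(u)$ are integral operators. The kernel of $F_u$ satisfies
\begin{equation}\label{eq:kernel}
\begin{aligned}
|F_u(x,x')|&\le C\beta(x-x'),\\
|F_u(x,x')-F_{\tilde u}(x,x')|&\le C\beta(x-x')\,(\beta*|u-\tilde u|)(x),
\end{aligned}
\end{equation}
and so does the kernel of $G_u$.}
\smallskip

At $u=0$ these operators are convolutions, with symbols related by $\hat G_0(\xi)=I-i\xi\hat F_0(\xi)$.

\smallskip
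{\it {\bf Condition D.} {\sl [Dissipativity]} For $\xi\in\R$, the spectral radius of $\hat G_0(\xi)$ is at most $1-\theta\xi^2/(1+\xi^2)$.}
\smallskip

The numerical viscosity is not required to commute with $Df$.

\begin{theorem}[$BV$ and $L^1$ bounds]\label{th:BV}
Under the conditions {\bf A}--{\bf D}, there are $\delta_0,C>0$ with the following property. If $\|\bar u\|_{L^\infty}+\TV(\bar u)\le\delta_0$, then all the iterates $\cS^m\bar u$ are defined, and
\begin{equation}\label{eq:BV}
\TV(\cS^m\bar u)\le C\,\TV(\bar u),\qquad \|\cS^m\bar u-\cS^{m'}\bar u\|_{L^1}\le C|m-m'|\TV(\bar u).
\end{equation}
If $\bar u'$ is a second such datum, then
\begin{equation}\label{eq:L1}
\|\cS^m\bar u-\cS^m\bar u'\|_{L^1}\le C\|\bar u-\bar u'\|_{L^1}\qquad\text{for all }m\ge0.
\end{equation}
\end{theorem}

The approximation with time step $\varepsilon$ is
\[
u_\varepsilon(t,x):=\bigl(\cS^{\lfloor t/\varepsilon\rfloor}[\bar u(\varepsilon\,\cdot)]\bigr)(x/\varepsilon).
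\]
By scaling, it obeys the $BV$ bound and \eqref{eq:L1} with a constant independent of $\varepsilon$ and $t$. Let $S_t$ be the vanishing viscosity semigroup of \cite{BB}.

\begin{theorem}[Convergence]\label{th:conv}
Assume the conditions {\bf A}--{\bf D}, and let $\bar u\in L^1$ have sufficiently small total variation. Then $u_\varepsilon(t)\to S_t\bar u$ in $L^1_{\rm loc}(\R)$ as $\varepsilon\to0$, uniformly for $t$ in bounded intervals.
\end{theorem}

\begin{corollary}[The two methods]\label{cor}
Under the condition {\bf A}, Theorems \ref{th:BV} and \ref{th:conv} apply in the following cases.

\noindent 1. The method \eqref{eq:BE}, if $Df(0)$ is invertible and the solution of small supremum norm is taken at each step. In particular,
\[
S_t\bar u=\lim_{m\to\infty}\Bigl(I+\frac tm\,\partial_xf(\cdot)\Bigr)^{-m}\bar u .
\]

\noindent 2. The method \eqref{eq:PM}, if $0\le\varrho\in C_c^\infty(\R)$, $\int\varrho\,dx=1$ and $\int x\varrho\,dx=0$.
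\end{corollary}

The invertibility of $Df(0)$ belongs to the formulation of the problem in \cite{Br}, and is achieved by passing to a moving frame. We do not treat \eqref{eq:BE} in a frame where a characteristic speed vanishes.

Our starting point is the method of Mascia and Nguyen \cite{MN} for dissipative systems with constant coefficients. Following \cite{Ka}, they use Cauchy integrals to define the total projections of the groups of eigenvalues attached to each speed $c_j$. A second reduction inside each group then produces a diffusion wave, and the rest of the solution decays exponentially. We carry out these two reductions around an arbitrary small solution $u^m=\cS^mu^0$, with operators on space-time in place of matrices.

The object to be reduced is suggested by travelling waves. If $u^{m+1}=u^m(\cdot-\sigma)$, then $v=\partial_xu^m$ satisfies
\[
F_{u^m}v=\int_0^\sigma v(\cdot-s)\,ds .
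\]
Because time is discrete, this eigenvalue problem is transcendental in $\sigma$. We regularize it and factor out a linear term $Z-\sigma$. The total projections of the \emph{speed operator} $Z$ split any solution $h$ of the linearized scheme into $n$ diffusion waves. The error vanishes where $u$ is constant, and also where $u$ and $h$ travel at a common speed. It is therefore controlled by an interaction estimate.

Several further ingredients are adapted from elsewhere. The principle that a decomposition must be exact on travelling waves is due to Bianchini and Bressan \cite{BB}. Propositions \ref{pr:mass} and \ref{pr:int} play the roles of their length and area functionals, and waves of different families are handled by a potential of Glimm type \cite{Gl}. Factorization of a pencil by an operator root is classical \cite{Ma}, and the damped inverse of Section \ref{sec:proj} is a form of the Feshbach--Schur reduction. The limit is identified through the uniqueness theorem of \cite{BD}.

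Section \ref{sec:exp} contains the expansions of the symbol and the reduction inside one group. Section \ref{sec:proj} constructs $Z$ and its projections. Sections \ref{sec:int} and \ref{sec:comm} give the {\it a priori} estimates, and Section \ref{sec:adm} deals with the admissibility of shocks. The theorems are proved in Section \ref{sec:main}. The appendix checks the conditions {\bf B}--{\bf D} for the two methods.

\subsection*{Notations and Definitions}
We set
\[
\tau_\sigma a:=a(\cdot-\sigma),\qquad E(\sigma):=\int_0^\sigma\tau_s\,ds,\qquad J:=e^{\partial_x^2},
\]
so that $\partial_xE(\sigma)=I-\tau_\sigma$. The operators $J\tau_\zeta$ and $JE(\zeta)$ extend, through their symbols, to entire functions of $\zeta\in\mathbb C$. Let $c_*:=1+\max|c_j|$ and $\|a\|_*:=\sum_{l\in\mathbb Z}\|a\|_{L^2(l,l+1)}$. Then $\|a\|_{L^1}\le\|a\|_*$, and convolution with $\beta$ maps finite measures boundedly into this norm.

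Fix an integer $M\ge0$, and let
\[
\Omega:=\{0,\dots,M\}\times\R,\qquad \Omega^-:=\{m\in\mathbb Z:m\le M\}\times\R .
\]
For $z=(m,x)$ we put $|z|=|m|+|x|$, and $dz$ is the product of counting and Lebesgue measures. A \emph{cell} is a set $\{m\}\times[l,l+1)$. For a function $a$ on $\Omega$ we write $a^m=a(m,\cdot)$, and we extend $a$ by zero to $\Omega^-$. The delay is $(Ta)^m=a^{m-1}$. An operator is \emph{causal} if level $m$ of its output depends only on the levels $\le m$ of its input. We use the norms
\[
\tn a:=\sum_m\|a^m\|_*,\qquad [a]_{\alpha,z}:=\bigl\|e^{-\alpha|\cdot-z|}a\bigr\|_{L^2},
\]
and we omit $z$ when it is fixed.

Three elementary facts will be used, with constants depending only on $\alpha>0$. First, summation over cells gives
\begin{equation}\label{eq:equiv}
\int_\Omega[a]_{\alpha,z}\,dz\simeq\tn a,\qquad
\sup_z\,[a]_{\alpha,z}\lesssim\sup_m\int_\R[a]_{\alpha,(m,x)}\,dx\simeq\sup_m\|a^m\|_* .
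\end{equation}
Second, the weighted Hardy inequality, applied in $m$ and then in $x$, gives on $\Omega^-$
\begin{equation}\label{eq:poinc}
[a-a(z)]_{\alpha,z}\lesssim[\partial_xa]_{\alpha,z}+[a-Ta]_{\alpha,z}.
\end{equation}
The same holds on $\Omega$, with level $0$ omitted from the last term. Third, let a symbol be bounded and holomorphic near
\[
\mathcal U_\alpha:=\{(\lambda,\xi):|\lambda|\le e^\alpha,\ |\operatorname{Im}\xi|\le\alpha\},
\]
where $\lambda$ stands for $T$ and $i\xi$ for $\partial_x$. It defines a causal operator whose norm for $[\cdot]_{\alpha,z}$ is at most twice its supremum on $\mathcal U_\alpha$. To see this, split the function into the four quadrants at $z$ and apply Plancherel's theorem with an exponential weight.

A \emph{background} is a function $u$ on $\Omega$ with $|u|\le\delta$. It defines the operators
\[
(Gh)^m:=G_{u^m}h^m,\qquad (Fh)^m:=F_{u^m}h^m,\qquad L:=I-TG,\qquad A_\sigma:=F-E(\sigma).
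\]
We write $L_0=I-TG_0$. By \eqref{eq:kernel}, $G-G_0$ and $F-F_0$ have norm $O(\delta)$ for $[\cdot]_{\alpha,z}$ when $\alpha\le\theta/2$.

Small parameters are fixed in the order $\nu,r,\mu,\kappa,\eta,\delta$, and every statement is meant for $\delta$ small enough. Constants in $\lesssim$ and $O(\cdot)$ may depend on the parameters already fixed. They never depend on $\delta$, $M$, $z$ or the background.

\section{Asymptotic expansions}\label{sec:exp}

We begin with the symbol at the state $0$. Let $\xi_*:=|\xi|(1+\xi^2)^{-1/2}$.

\begin{proposition}[Symbol]\label{pr:symbol}
Near $\xi=0$ one has $\hat G_0=\sum_jg_j\Pi_j$, where the $\Pi_j$ are holomorphic projections of rank one and
\begin{equation}\label{eq:gj}
g_j(\xi)=\exp\bigl(-ic_j\xi-d_j\xi^2+O(\xi^3)\bigr),\qquad d_j>0.
\end{equation}
Moreover, uniformly for $\xi\in\R$, $|\lambda|\le1$ and $0<\mu\le1$,
\begin{equation}\label{eq:res}
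\bigl|\bigl(1+\mu e^{-2\xi^2}-\lambda\hat G_0(\xi)\bigr)^{-1}\bigr|\lesssim\bigl(\xi_*^2+\mu e^{-2\xi^2}\bigr)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The symbol $\hat F_0$ is holomorphic in a strip and real for imaginary $\xi$, and $\hat F_0(0)=\Lambda$. Near $0$ its eigenvalues are thus simple, holomorphic, and real for imaginary $\xi$. This gives \eqref{eq:gj} with $d_j$ real, and the condition {\bf D} gives $d_j\ge\theta$.

Since $\hat G_0(\xi)\to0$ at infinity, the matrices $\hat G_0(\xi)$ with $\xi$ away from $0$ lie in a compact set of matrices of spectral radius less than $1$. Together with the expansion near $0$, this yields $|\hat G_0(\xi)^m|\lesssim(1-\theta'\xi_*^2)^m$ for some $\theta'>0$. Summing the geometric series, we obtain \eqref{eq:res}.
\end{proof}

For each $\mu$, the inverse in \eqref{eq:res} stays bounded on $\mathcal U_\alpha$ for small $\alpha$, because the matrix being inverted is a Lipschitz function there.

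The next result says that a solution travelling at speed $c_j$ is determined by one number.

\begin{proposition}[Reduction at a point]\label{pr:point}
There is $\nu\in(0,\theta/2)$ such that, for all $j$, all $z\in\Omega$ and all $H$ on $\Omega^-$ with $[H]_\nu<\infty$,
\begin{equation}\label{eq:point}
[H]_{\nu,z}\lesssim[LH]_{\nu,z}+[JA_{c_j}H]_{\nu,z}+|\be_j\cdot(J^2H)(z)|.
\end{equation}
This remains true if $L$ and $JA_{c_j}$ are changed by operators of norm $O(\delta)$. There is also an affine function $P$ of $(m,x)$, with $[P]_{\nu,z}\lesssim1$, such that
\begin{equation}\label{eq:P}
L_0P=0,\quad J(F_0-E(c_j))P=\be_j,\quad \be_j\cdot(J^2P)(z)=0,\quad \partial_xP=-\be_j/d_j .
\end{equation}
\end{proposition}

\begin{proof}
Perturbations of norm $O(\delta)$ can be absorbed, so we take the zero background. Let $X$ be the sum of the first two terms on the right of \eqref{eq:point}. The symbol
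\[
i\xi e^{-\xi^2}\bigl(\hat F_0-\hat E(c_j)\bigr)^{-1}=-\xi^2e^{-\xi^2}\bigl(e^{-ic_j\xi}-\hat G_0\bigr)^{-1}
\]
is holomorphic at $0$, because $e^{-ic_j\xi}-g_l$ vanishes to order two for $l=j$ and to order one otherwise. By the condition {\bf D}, it is bounded and holomorphic in a strip. Fix $\nu$ so that this symbol and that of $(L_0+J^2)^{-1}$ are bounded near $\mathcal U_\nu$.

Then $[\partial_xJ^2H]_\nu\lesssim X$. Also $(I-T)J^2H=J^2L_0H-TF_0\partial_xJ^2H$. By \eqref{eq:poinc}, the constant vector $\bar H=(J^2H)(z)$ satisfies $[J^2H-\bar H]_\nu\lesssim X$. From
\[
(L_0+J^2)(H-\bar H)=L_0H+J^2H-\bar H
\]
we get $[H-\bar H]_\nu\lesssim X$. Applying $JA_{c_j}$ gives $|(\Lambda-c_j)\bar H|\lesssim X$, and \eqref{eq:point} follows.

For \eqref{eq:P}, translate $z$ to the origin. For small real $p=i\xi$, let $H_p=g_j^me^{px}r_p$, where $r_p\in\operatorname{ran}\Pi_j$ is normalized by $\be_j\cdot(J^2H_p)(0)=1$. Then $L_0H_p=0$ and $J(F_0-E(c_j))H_p=(-d_jp+O(p^2))H_p$. Take $P=-d_j^{-1}\partial_pH_p|_{p=0}$.
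\end{proof}

A diffusion wave contains all the speeds near $c_j$. We encode them by an operator. For $r>0$, let $N$ act on the real space $\ell^2$ of sequences $(Y_k)_{k\ge0}$ by
\[
(NY)_k:=rY_{k+1}.
\]
Operators in $(m,x)$ act on sequences termwise, and so commute with $N$. Holomorphic functions of $N$ are defined by power series.

A \emph{$j$-wave} is a function $H=(H_k)_{k\ge0}:\Omega\to\ell^2\otimes\R^n$ with $\tn H<\infty$, to which we attach the residuals and the error
\[
a:=LH,\qquad b:=JA_{c_j+N}H,\qquad \cE(H):=\tn a+\tn b .
\]
For $t=m+s$ with $0\le m\le M$ and $0\le s<1$, its \emph{amplitude} and its \emph{local error} are
\[
y(t,\cdot):=\be_j\cdot J^2\tau_{s(c_j+N)}H^m,\qquad e(t,x):=[a]_{\nu,(m,x)}+[b]_{\nu,(m,x)} .
\]
Thus $y$ is $\ell^2$-valued. Both functions are set to zero for $t\notin[0,M+1)$. By \eqref{eq:equiv},
\begin{equation}\label{eq:e}
\iint e\,dx\,dt+\sup_t\int e\,dx+\sup e\lesssim\cE(H).
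\end{equation}

\begin{proposition}[Reduced equations]\label{pr:red}
One can fix $r\in(0,1)$, with $4r<\min(c_{j+1}-c_j)$, so that the following hold for every $j$-wave.

\noindent 1. For $t\notin\mathbb Z$ one has $\partial_ty+(c_j+N)\partial_xy=0$. The $L^1$-norms of the jumps of $y$ at $t=0,\dots,M$ have sum $O(\cE(H))$.

\noindent 2. Let $0\le t<M+1$, and let $\Box$ be the cell containing $(\lfloor t\rfloor,x)$. There are a real power series $p(\zeta)=\sum p_k\zeta^k$ and a linear map $\mathcal G:\ell^2\to L^2(\Box)$ of norm $O(1)$ such that, at $(t,x)$,
\begin{equation}\label{eq:ode}
|\partial_xy-p(N)y|+\|H_0-\mathcal Gy\|_{L^2(\Box)}\lesssim e .
\end{equation}
They depend on $j$, $(t,x)$ and the background, but not on $H$, and
\begin{equation}\label{eq:p}
|p_0|\lesssim\delta,\qquad \Bigl|p_1+\frac1{d_j}\Bigr|+\sum_{k\ge2}k|p_k|r^{k-1}\le\frac1{2d_j}.
\end{equation}
\end{proposition}

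\begin{proof}
The equation follows from the definition of $y$. Since $G=I-\partial_xF$, the jump at $t=m$ equals $\be_j\cdot(J^2a^m-\partial_xJb^{m-1})$. This proves the first part.

Let $t=m+s$ and $z=(m,x-sc_j)$. On the Hilbert space of functions on $\Omega^-$ with norm $[\cdot]_{\nu,z}$, consider the entire family
\[
\mathcal M(\zeta)h:=\bigl(Lh,\ JA_{c_j+\zeta}h,\ \be_j\cdot(J^2\tau_{s\zeta}h)(z)\bigr).
\]
By \eqref{eq:point}, $\mathcal M(0)$ has a real left inverse $\mathcal N_0$ of norm $O(1)$. Hence $\mathcal N(\zeta):=(\mathcal N_0\mathcal M(\zeta))^{-1}\mathcal N_0$ is a bounded holomorphic left inverse of $\mathcal M(\zeta)$ on a fixed disc $|\zeta|\le r_0$. Set
\[
\psi(\zeta):=\mathcal N(\zeta)(0,0,1),\qquad p(\zeta):=\be_j\cdot\bigl(\partial_xJ^2\tau_{s\zeta}\psi(\zeta)\bigr)(z).
\]
If $2r\le r_0$, we may substitute $N$ for $\zeta$. As $\mathcal M(N)H=(a,b,y(t,x))$, we find
\[
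[H-\psi(N)y(t,x)]_{\nu,z}\lesssim e(t,x).
\]
This gives \eqref{eq:ode}, with $\mathcal Gy$ the restriction of $(\psi(N)y)_0$ to $\Box$.

Finally, \eqref{eq:P} gives $\mathcal M(\zeta)(\be_j+\zeta P)=(0,0,1)+O(\delta+|\zeta|^2)$. Therefore
\[
\psi(\zeta)=\be_j+\zeta P+O(\delta+|\zeta|^2),\qquad p(\zeta)=-\zeta/d_j+O(\delta+|\zeta|^2).
\]
By Cauchy's estimates on $|\zeta|=2r$, the left side of the second inequality in \eqref{eq:p} is $O(r+\delta/r)$. It suffices to take $r$ small and $\delta\le r^2$.
\end{proof}

\begin{remark}
To leading order, \eqref{eq:ode} is Fick's law $Ny=-d_j\partial_xy$. The amplitude is then a diffusion wave: $\partial_ty+c_j\partial_xy=d_j\partial_{xx}y$.
\end{remark}

\section{Total projections}\label{sec:proj}

In this section we write an arbitrary function as a sum of $j$-waves. Call a family $\mathcal T_u$ of causal operators on $\Omega$, indexed by the backgrounds, \emph{regular} if it is uniformly bounded for the norms $[\cdot]_{\kappa,z}$ and $[\cdot]_{2\kappa,z}$, and if
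\begin{equation}\label{eq:reg}
[(\mathcal T_u-\mathcal T_{\tilde u})h]_{2\kappa,z}\lesssim[u-\tilde u]_{\kappa,z}\,[h]_{\kappa,z}.
\end{equation}
For $2\kappa\le\nu$, the families $F$ and $G$ are regular. This follows from \eqref{eq:kernel} and
\begin{equation}\label{eq:prod}
\bigl[(\beta*|a|)(\beta*|b|)\bigr]_{2\kappa}\lesssim[a]_\kappa[b]_\kappa ,
\end{equation}
which is proved by putting one factor in weighted $L^\infty$ and the other in weighted $L^2$. Sums and products of regular families are regular. So are uniformly bounded causal inverses, by the resolvent identity.

Define
\[
R:=(L+\mu J^2)^{-1},\qquad \cC:=\mu RJ,\qquad K:=J\cC .
\]
These operators satisfy
\begin{equation}\label{eq:fesh}
h=\cC Jh+RLh,\qquad (I-K)Jh=JRLh,\qquad L\cC=\mu J(I-K).
\end{equation}
Thus $\cC$ recovers a solution of the linearized scheme from its mollification. The regularized eigenvalue problem is given by the pencil
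\[
\Gamma(\zeta):=(\Lambda-\zeta)(I-K)+JA_\zeta\,\cC .
\]
For real $|\sigma|\le c_*$, the identities \eqref{eq:fesh} give
\begin{equation}\label{eq:GammaJ}
\Gamma(\sigma)Jh=JA_\sigma h+J(\Lambda-\sigma-A_\sigma)RLh .
\end{equation}
We also need the companion pencil $\Gamma^\sharp(\zeta):=\Gamma(\zeta)+\Lambda K-K\Lambda$.

\begin{proposition}[Speed operator]\label{pr:speed}
One can fix $\mu$ and $\kappa\le\nu/2$ so that $R$ is regular and, for $|\zeta|\le c_*$,
\begin{equation}\label{eq:fact}
\Gamma(\zeta)=Q(\zeta)(Z-\zeta),\qquad \|Z-\Lambda\|\le r/4 .
\end{equation}
Here $Q$ is holomorphic, the families $Z$, $Q(\zeta)$ and $Q(\zeta)^{-1}$ are regular uniformly in $\zeta$, and the bound holds for both weights. The pencil $\Gamma^\sharp$ has a factorization with the same properties. For constant backgrounds,
\begin{equation}\label{eq:inter}
(I-K)Z=Z^\sharp(I-K),\qquad (I-K)Q(\zeta)=Q^\sharp(\zeta)(I-K).
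\end{equation}
\end{proposition}

\begin{proof}
{\bf First step:} Write $\Gamma(\zeta)=\Lambda-\zeta+B(\zeta)$, where
\[
B(\zeta)=J\bigl(F-\Lambda-E(\zeta)+\zeta\bigr)\cC=\sum_{k\ge0}B_k\zeta^k .
\]
Take first the zero background, $|\zeta|\le2c_*$, $|\lambda|\le1$ and $\xi$ real. The symbol of the middle factor is $O(\xi_*e^{C|\xi|})$. By \eqref{eq:res}, the symbol of $B(\zeta)$ is bounded by a multiple of
\[
\frac{\mu\,\xi_*e^{-2\xi^2+C|\xi|}}{\xi_*^2+\mu e^{-2\xi^2}}\lesssim\sqrt\mu .
\]
The commutator of $\Lambda$ with $K$ equals that of $\Lambda-F_0$ with $K$, and obeys the same bound.

Given $\mu$, these symbols are bounded on some $\mathcal U_\alpha$, hence Lipschitz on a smaller one. We choose $\kappa$ so small that the bound $O(\sqrt\mu)$ persists on $\mathcal U_{2\kappa}$. For a general background, $R$ is given by a Neumann series and is regular, and the operators above change by at most $C_\mu\delta$. Thus, for small $\delta$,
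\[
\|B_k\|\le C\sqrt\mu\,(2c_*)^{-k},\qquad \|\Lambda K-K\Lambda\|\le C\sqrt\mu ,
\]
with $C$ independent of $\mu$.

{\bf Reduction step:} For small $\mu$, the map $Z\mapsto\Lambda+\sum B_kZ^k$ is a contraction on the real causal operators of norm at most $c_*$ for all the weights in question. Its fixed point satisfies $\|Z-\Lambda\|\le2C\sqrt\mu\le r/4$. Subtracting $0=\Lambda-Z+\sum B_kZ^k$ from $\Gamma(\zeta)$, we obtain \eqref{eq:fact} with
\[
Q(\zeta)=I-\sum_{k\ge1}B_k\sum_{l=0}^{k-1}\zeta^lZ^{k-1-l}=I+O(\sqrt\mu).
\]

Now subtract the fixed point equations for two backgrounds. By Cauchy's estimates, the differences of the $B_k$ satisfy \eqref{eq:reg} with constants $O((2c_*)^{-k})$. The terms containing $Z_u-Z_{\tilde u}$ carry a factor $O(\sqrt\mu)$ and are absorbed. So $Z$ is regular, and then so are $Q$ and $Q^{-1}$. The pencil $\Gamma^\sharp$ differs only in its coefficient $B_0$ and is treated in the same way.

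{\bf Final step:} For a constant background, the operators $T,F,G,J,E(\sigma),R$ commute. Hence $B_k$ commutes with $K$ for $k\ge1$. Moreover,
\[
\Gamma(0)=\Lambda(I-K)+FK,\qquad \Gamma^\sharp(0)=(I-K)\Lambda+FK,
\]
so that $(I-K)\Gamma(0)=\Gamma^\sharp(0)(I-K)$. It follows that $X:=(I-K)Z-Z^\sharp(I-K)$ solves
\[
X=\sum_{k\ge1}B_k\sum_{l=0}^{k-1}(Z^\sharp)^lXZ^{k-1-l}.
\]
The right side has norm $O(\sqrt\mu)\|X\|$, so $X=0$. The formula for $Q$ gives the second identity in \eqref{eq:inter}.
\end{proof}

Let $\gamma_j$ be the circle $|\zeta-c_j|=r/2$, and let $\gamma=\bigcup_j\gamma_j$. By \eqref{eq:fact}, these circles enclose the spectrum of $Z$, and $(\zeta-Z)^{-1}$ is regular uniformly on $\gamma$. For $h:\Omega\to\R^n$ with $\tn h<\infty$, set
\begin{equation}\label{eq:H}
H_{j,k}:=\frac1{2\pi i}\int_{\gamma_j}\Bigl(\frac{\zeta-c_j}r\Bigr)^k\cC(\zeta-Z)^{-1}Jh\,d\zeta,\qquad k\ge0.
\end{equation}
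We measure the failure of $(\zeta-Z)^{-1}$ to preserve solutions by
\[
\rho(\zeta):=(I-K)(\zeta-Z)^{-1}Jh,\qquad \cD(h):=\tn{Lh}+\sup_{\zeta\in\gamma}\tn{\rho(\zeta)} .
\]
The \emph{defect} $\cD(h)$ is finite by \eqref{eq:equiv}.

\begin{proposition}[Decomposition]\label{pr:dec}
The sequence $H_j=(H_{j,k})_k$ is a $j$-wave with $\cE(H_j)\lesssim\cD(h)$. With $w:=\cC ZJh$, one has
\begin{equation}\label{eq:dec}
h=\sum_jH_{j,0}+RLh,\qquad w=\sum_j\bigl((c_j+N)H_j\bigr)_0,\qquad \tn{ZJh-Jw}\lesssim\cD(h).
\end{equation}
\end{proposition}

\begin{proof}
The functions $H_{j,k}$ are real, and the scalar factor in \eqref{eq:H} has modulus $2^{-k}$. Applying $c_j+N$ to $H_j$ multiplies the integrand by $\zeta$. Therefore the residuals of $H_j$ are obtained by replacing $\cC(\zeta-Z)^{-1}Jh$ in \eqref{eq:H} with
\begin{align*}
L\cC(\zeta-Z)^{-1}Jh&=\mu J\rho(\zeta),\\
JA_\zeta\cC(\zeta-Z)^{-1}Jh&=(\zeta-\Lambda)\rho(\zeta)-Q(\zeta)Jh .
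\end{align*}
The last term is holomorphic inside $\gamma_j$ and does not contribute. Hence $\cE(H_j)\lesssim\cD(h)$.

The two identities in \eqref{eq:dec} follow from \eqref{eq:fesh}, since the total projections of $Z$ add up to $I$. Finally, $ZJh-Jw=(2\pi i)^{-1}\int_\gamma\zeta\rho(\zeta)\,d\zeta$.
\end{proof}

\section{Interaction estimates}\label{sec:int}

The amplitudes obey no maximum principle. The following lemma takes its place.

\begin{lemma}\label{le:hilbert}
Let $N$ be an operator of norm at most $r$ on a real Hilbert space, let $Y\in W^{1,1}(\R)$ take values in that space, and let $e\in L^1(\R)$. Suppose that for almost every $x$ there is a real series $p$ satisfying \eqref{eq:p} and $|Y'-p(N)Y|\le e$. Set
\[
\omega:=Y/|Y|,\qquad s:=\langle N\omega,\omega\rangle,\qquad q:=|N\omega-s\omega|,
\]
with $\omega=0$ where $Y=0$. Then, almost everywhere,
\begin{equation}\label{eq:diss}
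\Bigl|(s|Y|)'-\langle\omega,NY'\rangle+\frac{q^2|Y|}{d_j}\Bigr|\le\frac{q^2|Y|}{2d_j}+e .
\end{equation}
If $\eta>0$ and $\delta$ is small in terms of $\eta$, then
\begin{equation}\label{eq:slow}
\int\bigl(|NY|-3\eta|Y|\bigr)_+dx\le C_\eta\int\bigl(q^2|Y|+e\bigr)dx .
\end{equation}
\end{lemma}

\begin{proof}
The quantities to be differentiated are Lipschitz functions of $Y$. Their derivatives vanish almost everywhere on $\{Y=0\}$, so we work where $Y\neq0$. Since $|(N^k-s^k)\omega|\le kr^{k-1}q$, the bound \eqref{eq:p} gives
\begin{equation}\label{eq:pN}
\bigl|p(N)\omega-p(s)\omega+d_j^{-1}(N-s)\omega\bigr|\le q/(2d_j).
\end{equation}
Now $|Y|\omega'$ is the part of $Y'$ orthogonal to $\omega$, whence
\[
(s|Y|)'-\langle\omega,NY'\rangle=\langle\omega',NY\rangle=\langle(N-s)\omega,Y'\rangle .
\]
As $(N-s)\omega\perp\omega$ and $q\le1$, \eqref{eq:diss} follows from \eqref{eq:pN}.

The bound \eqref{eq:pN} also gives
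\[
|Y|'=p(s)|Y|+O(q|Y|+e),\qquad |Y||s'|\lesssim q|Y|+e .
\]
If $|p_0|\le\eta/(4d_j)$ and $|s|\ge\eta$, then $p(s)\operatorname{sgn}s\le-\eta/(4d_j)$. For $\chi:=(|s|-\eta)_+$, we obtain
\[
\bigl(\chi^2|Y|\operatorname{sgn}s\bigr)'\le-\frac\eta{4d_j}\chi^2|Y|+C\chi q|Y|+Ce .
\]
Integration and Young's inequality yield $\int\chi^2|Y|\le C_\eta\int(q^2|Y|+e)$. To conclude, observe that $|N\omega|\le|s|+q\le3\eta+(\chi^2+q^2)/\eta$.
\end{proof}

\begin{proposition}[One wave]\label{pr:mass}
Let $y$ be the amplitude of a $j$-wave $H$, and define $s,q$ from $y$ as above. Then
\begin{equation}\label{eq:mass}
\sup_m\|H_0^m\|_*+\sup_t\|y(t)\|_{L^1}+\sup|y|+\iint q^2|y|\,dx\,dt\lesssim\cE(H).
\end{equation}
Moreover,
\begin{equation}\label{eq:bal}
\partial_t|y|+\partial_x\bigl((c_j+s)|y|\bigr)\quad\text{is a measure on $\R^2$ of total variation }O(\cE(H)).
\end{equation}
\end{proposition}

\begin{proof}
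For $t\notin\mathbb Z$, the expression in \eqref{eq:bal} equals $\partial_x(s|y|)-\langle\omega,N\partial_xy\rangle$. By \eqref{eq:diss}, it is at most $-q^2|y|/(2d_j)+Ce$. Integrate this, using \eqref{eq:e} and the bound on the jumps in Proposition \ref{pr:red}. We obtain the bounds on $\|y(t)\|_{L^1}$ and on $\iint q^2|y|$. The first of them also controls the last jump, at $t=M+1$, and then \eqref{eq:diss} gives \eqref{eq:bal}. Integrating \eqref{eq:ode} in $x$ bounds $\|\partial_xy(t)\|_{L^1}$ and $\|H_0^m\|_*$.
\end{proof}

Let $[h\wedge h']_z$ be the area of the parallelogram spanned by $h$ and $h'$ for the Hilbert norm $[\cdot]_{\kappa,z}$. The next estimate shows that two solutions are locally proportional, up to an error that is integrable over all of $\Omega$.

\begin{proposition}[Two waves]\label{pr:int}
For $j=1,\dots,n$, let $H_j$ and $H'_j$ be $j$-waves on the same background. Put $h=\sum H_{j,0}$ and $\cE=\sum\cE(H_j)$, and define $h'$ and $\cE'$ likewise. Then
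\[
\int_\Omega[h\wedge h']_z\,dz\lesssim\cE\cE' .
\]
\end{proposition}

\begin{proof}
{\bf Reduction step:} The area is $2^{-1/2}$ times the weighted $L^2(\Omega\times\Omega)$-norm of $h\otimes h'-h'\otimes h$. Splitting into cells and integrating in $z$, we get
\[
\int_\Omega[h\wedge h']_z\,dz\lesssim\sum_{\Box_1,\Box_2}e^{-\frac\kappa2\operatorname{dist}(\Box_1,\Box_2)}\|h\otimes h'-h'\otimes h\|_{L^2(\Box_1\times\Box_2)} .
\]
Apply \eqref{eq:ode} at a point of the unit square above each cell, and average over both points. The maps $\mathcal G$ are the same for $h$ and $h'$. By \eqref{eq:e} and \eqref{eq:mass}, the terms containing a local error contribute $O(\cE\cE')$. It remains to show, for all $j,l$, that
\begin{equation}\label{eq:goal}
\int_\R e^{-\frac\kappa2|\Delta|}\mathcal I(\Delta)\,d\Delta\lesssim\cE\cE',\qquad
\mathcal I(\Delta):=\iiint e^{-\frac\kappa2|x_1-x_2|}|Y|\,dx_1dx_2dt,
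\end{equation}
where
\[
Y:=y_j(t+\Delta,x_1)\otimes y'_l(t,x_2)-y'_j(t+\Delta,x_1)\otimes y_l(t,x_2)\in\ell^2\otimes\ell^2 .
\]
Note that $\mathcal I$ is bounded, since $M$ is finite.

{\bf Different families:} Let $j\ne l$, and let $\chi$ be a bounded primitive of $e^{-\kappa|x|/2}$. Differentiate
\[
\iint\chi(x_1-x_2)\,|y_j(t+\Delta,x_1)|\,|y'_l(t,x_2)|\,dx_1dx_2
\]
in $t$ by means of \eqref{eq:bal}. The difference of the two speeds has a fixed sign and modulus at least $2r$. The source terms contribute $O(\cE\cE')$ in total. The other product in $Y$ is treated alike. Hence $\mathcal I(\Delta)\lesssim\cE\cE'$ for all $\Delta$.

{\bf Same family:} Let $j=l$, $N_1=N\otimes I$ and $N_2=I\otimes N$. We write $\mathfrak r$ for any nonnegative function whose integral in $(t,x_1,x_2)$ is at most $C_\eta\cE\cE'$, uniformly in $\Delta$. Between its jumps in $t$, whose $L^1$-norms have sum $O(\cE\cE')$, the function $Y$ solves
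\[
\partial_tY+(c_j+N_1)\partial_{x_1}Y+(c_j+N_2)\partial_{x_2}Y=0 .
\]
The series in \eqref{eq:ode} is the same for $y_j$ and $y_j'$. Thus $|\partial_{x_k}Y-p(N_k)Y|\le\mathfrak r$ for $k=1,2$, with $p$ taken at the corresponding point.

We apply \eqref{eq:diss} in each variable and integrate the equation for $|Y|$. This gives $\iiint(q_1^2+q_2^2)|Y|\lesssim\cE\cE'$, where $q_k$ is associated with $N_k$. By \eqref{eq:slow},
\begin{equation}\label{eq:NY}
|N_1Y|+|N_2Y|\le6\eta|Y|+\mathfrak r,\qquad |\partial_{x_1}Y|\le C_0\eta|Y|+\mathfrak r,
\end{equation}
where $C_0$ does not depend on $\eta$. The definition of $N$ gives $|Y|\le|Y_{00}|+r^{-1}(|N_1Y|+|N_2Y|)$. For $12\eta\le r$ we deduce
\begin{equation}\label{eq:Y00}
|Y|\le2|Y_{00}|+\mathfrak r .
\end{equation}

When $\Delta=0$, the entry $Y_{00}$ vanishes on $x_1=x_2$. An integration by parts then shows that
\[
\frac\kappa2\int e^{-\frac\kappa2|x_1-x_2|}|Y_{00}|\,dx_1\le\int e^{-\frac\kappa2|x_1-x_2|}|\partial_{x_1}Y|\,dx_1 .
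\]
If $8C_0\eta\le\kappa$, this inequality, \eqref{eq:NY} and \eqref{eq:Y00} yield $\mathcal I(0)\lesssim\cE\cE'$.

For general $\Delta$, we have $\partial_\Delta Y=-(c_j+N_1)\partial_{x_1}Y$ as long as $t+\Delta\notin\mathbb Z$. A given integer lies between $t$ and $t+\Delta$ for a set of $t$ of measure $|\Delta|$, so the jumps contribute $O(|\Delta|\cE\cE')$. By \eqref{eq:NY},
\[
\mathcal I(\Delta)\le c_*C_0\eta\,\Bigl|\int_0^\Delta\mathcal I\Bigr|+C_\eta(1+|\Delta|)\cE\cE' .
\]
We fix $\eta$ with $12\eta\le r$ and $8c_*C_0\eta\le\kappa$. Gronwall's lemma then gives \eqref{eq:goal}.
\end{proof}

\section{Commutator estimates}\label{sec:comm}

From now on the background is an orbit of the scheme. With $v:=\partial_xu$, we assume
\begin{equation}\label{eq:orbit}
u^{m+1}=\cS u^m\quad(0\le m<M),\qquad \|u^m\|_{L^\infty}+\|v^m\|_*\le\delta\quad(0\le m\le M).
\end{equation}
Translation invariance gives $v^{m+1}=G_{u^m}v^m$ and $\partial_x\Phi(u^m)=F_{u^m}v^m$. Hence $Lv$ is supported on level $0$, with $\tn{Lv}\le\delta$, and
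\begin{equation}\label{eq:travel}
u^{m+1}-\tau_\sigma u^m=-(A_\sigma v)^m\qquad(0\le m<M).
\end{equation}

\begin{proposition}[Local defect]\label{pr:defect}
Let $\sigma$ be real with $\min_j|\sigma-c_j|\le r/3$, and let $\zeta\in\gamma$. At every $z\in\Omega$,
\begin{align}
[\rho(\zeta)]_{2\kappa}&\lesssim[Lh]_\kappa+[v]_\kappa[A_\sigma h]_\kappa+[h]_\kappa[A_\sigma v]_\kappa,\label{eq:rho}\\
[A_\sigma v]_\kappa&\lesssim[(Z-\sigma)Jv]_\kappa+[Lv]_\kappa .\label{eq:Av}
\end{align}
\end{proposition}

\begin{proof}
{\bf First step:} We show that $g:=A_\sigma h$ almost solves the linearized scheme. Write $\tau=\tau_\sigma$ and $F_+=F_{u^{m+1}}$. Since $\partial_xg^m=\tau h^m-G_{u^m}h^m$, we have
\[
h^{m+1}=\tau h^m-\partial_xg^m+(Lh)^{m+1}.
\]
Apply $F_+-E(\sigma)$, and use $\tau F_{u^m}=F_{\tau u^m}\tau$ and $E(\sigma)\partial_x=I-\tau$. The result is
\begin{multline*}
(Lg)^{m+1}=(G_{u^{m+1}}-G_{u^m})g^m+(\partial_xF_+-F_+\partial_x)g^m\\
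+(F_+-F_{\tau u^m})\tau h^m+(A_\sigma Lh)^{m+1}.
\end{multline*}
On level $0$ one simply has $(Lg)^0=(A_\sigma Lh)^0$.

The commutator with $\partial_x$ is the limit of $s^{-1}(F_{\tau_{-s}u^{m+1}}-F_+)$ as $s\to0$. Therefore \eqref{eq:kernel} and \eqref{eq:travel} give
\begin{multline}\label{eq:Lg}
|(Lg)^{m+1}|\lesssim\bigl(\beta*(|Fv|^m+|v|^{m+1})\bigr)\,(\beta*|g^m|)\\
+\bigl(\beta*|(A_\sigma v)^m|\bigr)(\beta*|h^m|)+\beta*|(Lh)^{m+1}|,
\end{multline}
where all superscripts denote levels. By \eqref{eq:prod}, $[Lg]_{2\kappa}$ is bounded by the right side of \eqref{eq:rho}.

For $h=v$, the factors containing $v$ but not $g=A_\sigma v$ are $O(\delta)$ in $L^\infty$. Then \eqref{eq:Lg} gives $[Lg]_\kappa\lesssim\delta[g]_\kappa+[Lv]_\kappa$. As $g=\cC Jg+RLg$, we get $[g]_\kappa\lesssim[Jg]_\kappa+[Lv]_\kappa$. Now \eqref{eq:Av} follows from \eqref{eq:GammaJ} and \eqref{eq:fact}.

{\bf Final step:} Let $\mathcal T=(\zeta-Z)^{-1}Q(\sigma)^{-1}$, and define $\mathcal T^\sharp$ similarly. We have $|\zeta-\sigma|\ge r/6$ and
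\[
(\zeta-\sigma)(\zeta-Z)^{-1}=I+\mathcal T\,\Gamma(\sigma).
\]
By \eqref{eq:fesh} and \eqref{eq:GammaJ},
\[
[\rho(\zeta)]_{2\kappa}\lesssim[Lh]_\kappa+[(I-K)\mathcal TJg]_{2\kappa}.
\]
Set $\Theta:=(I-K)\mathcal T-\mathcal T^\sharp(I-K)$, so that
\[
(I-K)\mathcal TJg=\mathcal T^\sharp JRLg+\Theta Jg .
\]
The first term was estimated in the first step. The family $\Theta$ is regular, and by \eqref{eq:inter} it vanishes on constant backgrounds. We compare $u$ with the constant $u(z)$. By \eqref{eq:reg}, \eqref{eq:poinc}, and \eqref{eq:travel} with $\sigma=0$,
\[
[\Theta Jg]_{2\kappa}\lesssim[u-u(z)]_\kappa[g]_\kappa\lesssim[v]_\kappa[g]_\kappa .
\]
This proves \eqref{eq:rho}.
\end{proof}

The left side of \eqref{eq:rho} does not involve $\sigma$. We may therefore choose the best speed separately at each point.

\begin{proposition}[Linear stability]\label{pr:lin}
Under \eqref{eq:orbit}, every $h$ with $\tn h<\infty$ satisfies
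\[
\sup_m\|h^m\|_*\lesssim\cD(h)\lesssim\tn{Lh}.
\]
In particular, $\cD(v)\lesssim\delta$.
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{eq:dec} and \eqref{eq:mass}. Let $w=\cC ZJv$. If $H$ is a $j$-wave, then $(c_j+N)H$ is a $j$-wave with error $O(\cE(H))$. Hence \eqref{eq:dec}, Proposition \ref{pr:int} and \eqref{eq:equiv} give
\begin{equation}\label{eq:wedge}
\int_\Omega\bigl([h\wedge v]_z+[h\wedge w]_z\bigr)dz\lesssim\cD(h)\cD(v).
\end{equation}

{\bf Choice of the speed:} Fix $z$ and write $[\cdot]=[\cdot]_{\kappa,z}$. We may assume $h\neq0$ and $v\ne0$, since otherwise the products in \eqref{eq:rho} vanish. Let $\sigma_0\in\R$ minimize $[w-\sigma_0v]$. We claim that
\begin{equation}\label{eq:geom}
[h][w-\sigma_0v]\lesssim[h\wedge v]+[h\wedge w].
\end{equation}
Write $v=\alpha_1h+v'$ and $w=\alpha_2h+w'$ with $v',w'\perp h$. The right side of \eqref{eq:geom} is then $[h]([v']+[w'])$. Recall that $[w]\lesssim[v]$. If $[v']\ge[v]/2$, then $[w-\sigma_0v]\le[w]\lesssim[v']$. Otherwise $|\alpha_2/\alpha_1|\lesssim1$, and $[w-\sigma_0v]\le[w'-(\alpha_2/\alpha_1)v']$. This proves the claim.

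If $\sigma_0$ is within $r/3$ of some $c_j$, take $\sigma=\sigma_0$. If not, $Z-\sigma_0$ has an inverse of norm at most $12/r$, and we take $\sigma=c_1$. In both cases $[(Z-\sigma)Jv]\lesssim[(Z-\sigma_0)Jv]$. By \eqref{eq:Av},
\[
[A_\sigma v]\lesssim[w-\sigma_0v]+[ZJv-Jw]+[Lv].
\]
Splitting $h$ into a multiple of $v$ and an orthogonal part, we also find
\[
[v][A_\sigma h]\lesssim[h][A_\sigma v]+[h\wedge v].
\]
Inserting these bounds in \eqref{eq:rho}, we obtain at every $z$
\[
[\rho(\zeta)]_{2\kappa}\lesssim[Lh]+[h\wedge v]+[h\wedge w]+[h]\bigl([ZJv-Jw]+[Lv]\bigr).
\]
We integrate in $z$, using \eqref{eq:wedge}, \eqref{eq:dec} and $\sup_z[h]\lesssim\cD(h)$. This gives
\begin{equation}\label{eq:closed}
\cD(h)\le C_1\tn{Lh}+C_1\cD(v)\cD(h),
\end{equation}
with $C_1$ independent of $M$.

{\bf Induction on the final time:} For $0\le m\le M$, let $\cD_m$ be the defect of $v$ computed with final time $m$, and let $\cD_{-1}=0$. All our operators were built from causal ones by series and iteration. Thus raising the final time from $m-1$ to $m$ leaves $\rho(\zeta)$ unchanged on the old levels. The new level contributes $O(\delta)$ by \eqref{eq:equiv}, so $\cD_m\le\cD_{m-1}+C_2\delta$.

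If $\cD_{m-1}\le2C_1\delta$, then \eqref{eq:closed} with $h=v$ gives
\[
\cD_m\le C_1\delta+C_1(2C_1+C_2)^2\delta^2\le2C_1\delta .
\]
Hence $\cD(v)\le2C_1\delta$, and the last term of \eqref{eq:closed} can be absorbed.
\end{proof}

\section{Admissibility}\label{sec:adm}

A weak solution $u$ has an \emph{approximate jump} $(u_-,u_+,\sigma)$ at $(t_0,x_0)$ if $u_-\ne u_+$ and the mean of $|u-U|$ over discs shrinking to that point tends to zero. Here $U=u_\pm$ for $\pm(x-x_0-\sigma(t-t_0))>0$. The state $u_+$ then lies on one of the Hugoniot curves through $u_-$. The jump is \emph{Liu admissible} if every state $u_*$ between $u_-$ and $u_+$ on that curve is joined to $u_-$ by a shock of speed $\sigma_*\ge\sigma$.

We verify this condition without constructing shock profiles. The first ingredient says that waves which stay near a line must travel at its speed. Consider the strips
\[
\Sigma=\{(t,x):|t-t_1|\le\ell,\ |x-x_1-\sigma(t-t_1)|\le\vartheta\ell\},\qquad \ell^{-1/2}\le\vartheta\le1,\quad|\sigma|\le c_* .
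\]

\begin{lemma}\label{le:strip}
Under \eqref{eq:orbit}, one has $\displaystyle\int_{\Sigma\cap\Omega}|JA_\sigma v|\,dz\lesssim\delta\sqrt\vartheta\,\ell$.
\end{lemma}

\begin{proof}
Let $H_j$ be the waves of $v$, which have error $O(\delta)$. Fix $j$, let $y$ be the amplitude of $H_j$, and put
\[
N_\sigma=c_j+N-\sigma,\qquad s_\sigma=c_j+s-\sigma,\qquad W(Y)=\langle N_\sigma Y,Y\rangle/|Y| .
\]
The function $W$ is Lipschitz and positively homogeneous, and $W(y)=s_\sigma|y|$. Test \eqref{eq:bal} on $|t-t_1|\le\ell$ with the function $x-x_1-\sigma(t-t_1)$, truncated at $\pm\vartheta\ell$. This gives $|\iint_\Sigma W(y)|\lesssim\delta\vartheta\ell$.

The same bound holds for $\tilde y=(I+N_\sigma/(4c_*))y$, which is also the amplitude of a wave with error $O(\delta)$. Since $\tilde y=(1+s_\sigma/(4c_*))y+O(q|y|)$, we have
\[
W(\tilde y)-W(y)=s_\sigma^2|y|/(4c_*)+O(q|y|).
\]
By \eqref{eq:mass} and the Cauchy--Schwarz inequality, $\iint_\Sigma q|y|\lesssim\delta\sqrt\ell\le\delta\vartheta\ell$. Thus $\iint_\Sigma s_\sigma^2|y|\lesssim\delta\vartheta\ell$. A second use of Cauchy--Schwarz gives
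\[
\iint_\Sigma|N_\sigma y|\le\iint_\Sigma(|s_\sigma|+q)|y|\lesssim\delta\sqrt\vartheta\,\ell .
\]

Apply \eqref{eq:ode} to the waves $N_\sigma H_j$, and use \eqref{eq:dec} with $w=\cC ZJv$. The sum of $\|w-\sigma v\|_{L^2(\Box)}$ over the cells meeting $\Sigma$ is then $O(\delta\sqrt\vartheta\ell)$. This holds for every translate of $\Sigma$, so $\int_{\Sigma\cap\Omega}[w-\sigma v]_{\kappa,z}\,dz$ obeys the same bound. Finally, by \eqref{eq:GammaJ}, \eqref{eq:fact} and \eqref{eq:dec},
\[
\tn{JA_\sigma v-Q(\sigma)J(w-\sigma v)}\lesssim\delta .\qedhere
\]
\end{proof}

\begin{proposition}[Liu condition]\label{pr:liu}
Consider orbits satisfying \eqref{eq:orbit} for all $M$, rescaled with steps $\varepsilon\to0$. Suppose that they converge in $L^1_{\rm loc}$ to a weak solution of \eqref{eq:cl}. Then every approximate jump of the limit at a positive time is Liu admissible.
\end{proposition}

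\begin{proof}
Let the jump belong to the $j$-th family, so that $\sigma=c_j+O(\delta)$. Let $u_*$ lie strictly between $u_-$ and $u_+$ on the Hugoniot curve, with speed $\sigma_*$. The tangent to this curve is $\be_j+O(\delta)$, so $\be_j\cdot u_*$ lies strictly between $\be_j\cdot u_-$ and $\be_j\cdot u_+$. Set
\[
\Psi_0:=f(u_\pm)-\sigma u_\pm,\qquad b:=f(u_*)-\sigma u_*-\Psi_0=(\sigma_*-\sigma)(u_*-u_-).
\]
With $b_j=\be_j\cdot b$, we have $b=b_j\be_j+O(\delta|b_j|)$. Let $\iota$ be the sign of $\be_j\cdot(u_+-u_-)$. We must show that $\iota b_j\ge0$.

{\bf First step:} Fix $\vartheta\in(0,1)$ and return to the variables with $\varepsilon=1$. A diagonal argument gives a sequence of orbits $u$, and of strips $\Sigma$ centred at the jump, such that the mean of $|u-U|$ over $\Sigma\cap\Omega$ tends to zero. Along it, $\ell\to\infty$, the distance from $\Sigma$ to level $0$ tends to infinity, and we take $M$ above $\Sigma$. The symbol $o(1)$ refers to this sequence.

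Let $\Psi:=\Phi(u)-E(\sigma)u$ on each level. By \eqref{eq:kernel}, $|J\Psi-\Psi_0|\lesssim\beta*|u-u_\pm|$ for either sign. So the means of $|J\Psi-\Psi_0|$ and of $|J^2u-U|$ over the strip are $o(1)$. Let $a_m$ be the supremum of $|J\Psi-\Psi_0|$ on level $m$ of $\Sigma$. Since $\partial_xJ\Psi=JA_\sigma v$, Lemma \ref{le:strip} shows that the mean of the $a_m$ is at most $C\sqrt\vartheta+o(1)$.

For $z=(m,x)$ in the concentric strip of half the size,
\[
[J\Psi-\Psi_0]_{\nu,z}\lesssim\sum_{m'}e^{-\nu|m-m'|}a_{m'}+o(1).
\]
By Chebyshev's inequality, we can choose a level $m$ of the smaller strip on which this bound is $C\sqrt\vartheta+o(1)$ and the mean of $|J^2u-U|$ is $o(1)$. On this level, and within the smaller strip, $J^2u$ passes from near $u_-$ to near $u_+$. At the first crossing of the value $\be_j\cdot u_*$ during this passage, we obtain a point $z$ with
\begin{equation}\label{eq:cross}
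\begin{gathered}
\be_j\cdot J^2(u-u_*)(z)=0,\qquad \iota\,\be_j\cdot\partial_xJ^2u(z)\ge0,\\
[J\Psi-\Psi_0]_{\nu,z}\lesssim\sqrt\vartheta+o(1).
\end{gathered}
\end{equation}

{\bf Final step:} Let $D=u-u_*$, and let $\bar G$ and $\bar F$ be the averages of $G$ and $F$ over the segment from $u_*$ to $u$. On the levels $m\geq1$,
\[
(I-T\bar G)D=0,\qquad J(\bar F-E(\sigma))D=-b+J\Psi-\Psi_0 .
\]
The two operators on the left are within $O(\delta)$ of $L_0$ and $J(F_0-E(c_j))$. We apply \eqref{eq:point} with these operators to $D+b_jP$. The levels $m\le0$ contribute $o(1)$. By \eqref{eq:P} and \eqref{eq:cross},
\[
[D+b_jP]_{\nu,z}\lesssim\delta|b_j|+\sqrt\vartheta+o(1).
\]
It follows that
\[
\be_j\cdot\partial_xJ^2u(z)=b_j/d_j+O(\delta|b_j|+\sqrt\vartheta)+o(1).
\]
For small $\delta$, the sign condition in \eqref{eq:cross} now gives $\iota b_j\ge-C\sqrt\vartheta$. We conclude by letting $\vartheta\to0$.
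\end{proof}

\section{Proof of main results}\label{sec:main}

We use the following known result.

\begin{lemma}[Uniqueness \cite{BB,BD}]\label{le:uniq}
Under the condition {\bf A}, the vanishing viscosity limits of \eqref{eq:cl} form an $L^1$-Lipschitz semigroup $S_t$. Its domain contains all the $L^1$ functions of sufficiently small total variation. Let $u$ be a weak solution which is continuous in time with values in $L^1$, takes values in this domain, and has only Liu admissible approximate jumps. Then $u(t)=S_tu(0)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:BV}]
Fix $\delta$ so small that all the previous statements hold. Applying \eqref{eq:kernel} to difference quotients, we get
\begin{equation}\label{eq:one}
|\partial_x\cS u|+|\cS u-u|\lesssim\beta*|\partial_xu|
\end{equation}
for every $u$ of bounded variation in the domain of $\cS$. In particular $\cS u-u\in L^1$, so $\cS$ preserves the limit at $-\infty$.

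Let $u^0:=\cS\bar u$. Then $\|v^0\|_*\lesssim\TV(\bar u)$, and \eqref{eq:orbit} holds for $M=0$ if $\delta_0$ is small. Suppose that it holds for some $M$. Proposition \ref{pr:lin} with $h=v$, followed by \eqref{eq:one}, gives
\[
\|v^{M+1}\|_*\le C\,\TV(\bar u),\qquad \|u^{M+1}\|_{L^\infty}\le\|\bar u\|_{L^\infty}+C\,\TV(\bar u),
\]
with $C$ independent of $M$. For $\delta_0$ small compared with $\delta$, \eqref{eq:orbit} thus holds for $M+1$. By induction and \eqref{eq:one}, we obtain \eqref{eq:BV}.

To prove \eqref{eq:L1}, we may assume $\bar u-\bar u'\in L^1$. The data $\bar u_s=\bar u'+s(\bar u-\bar u')$, $0\le s\le1$, satisfy the smallness assumption. The function $h^m=\partial_s\cS^{m+1}\bar u_s$ solves the scheme linearized along the orbit of $\cS\bar u_s$. Hence
\[
\tn{Lh}=\|G_{\bar u_s}(\bar u-\bar u')\|_*\lesssim\|\bar u-\bar u'\|_{L^1}.
\]
Proposition \ref{pr:lin} and an integration in $s$ give \eqref{eq:L1}.
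\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conv}]
By \eqref{eq:BV},
\[
\TV(u_\varepsilon(t))\le C\,\TV(\bar u),\qquad \|u_\varepsilon(t)-u_\varepsilon(t')\|_{L^1}\le C(|t-t'|+\varepsilon).
\]
By Helly's theorem, every sequence $\varepsilon\to0$ has a subsequence along which $u_\varepsilon(t)\to u(t)$ in $L^1_{\rm loc}$, locally uniformly in $t$. The limit has small total variation, is Lipschitz in time with values in $L^1$, and satisfies $u(0)=\bar u$.

Comparing a function $a$ with the constant $a(x)$ and using \eqref{eq:kernel}, we find $\|\Phi(a)-f(a)\|_{L^1}\lesssim\TV(a)$. After rescaling, the flux of the scheme thus differs from $f(u_\varepsilon)$ by $O(\varepsilon)$ in $L^1$. Summation by parts in the condition {\bf B} shows that $u$ is a weak solution of \eqref{eq:cl}.

Its approximate jumps are Liu admissible by Proposition \ref{pr:liu}. Lemma \ref{le:uniq} gives $u(t)=S_t\bar u$. Since the limit does not depend on the subsequence, the whole family converges.
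\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The conditions {\bf B}, {\bf C} and {\bf D} are verified for both methods in the appendix.
\end{proof}

\section*{Appendix}

\subsection*{Backward Euler method}
We may assume $f(0)=0$. Let $\phi$ be the local inverse of $f$. The equation $w+\partial_xf(w)=u$ is equivalent to
\[
\partial_x\Phi+\phi(\Phi)=u,\qquad w=\phi(\Phi).
\]
The operator $\partial_x+\Lambda^{-1}$ has a bounded Green function which decays exponentially. By the implicit function theorem in $L^\infty$, there is a unique small solution $\Phi(u)$ for small $u$. It depends smoothly on $u$, commutes with translations, and equals $f(u)$ on constants. With $\cS u=\phi(\Phi(u))$, this is the condition {\bf B}.

Put $V_u=D\phi(\Phi(u))$. Then $F_u=(\partial_x+V_u)^{-1}$ and $G_u=V_uF_u$. The Neumann series around $\partial_x+\Lambda^{-1}$ bounds both kernels by $Ce^{-3\theta|x-x'|}$, for some $\theta>0$. Integrating $F$ along a segment gives
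\[
|V_u-V_{\tilde u}|\lesssim e^{-3\theta|\cdot|}*|u-\tilde u| .
\]
The identity $F_u-F_{\tilde u}=F_u(V_{\tilde u}-V_u)F_{\tilde u}$ now yields \eqref{eq:kernel} for $F$, and then for $G$.

Finally, $\hat G_0(\xi)=(I+i\xi\Lambda)^{-1}$ has eigenvalues of modulus $(1+c_j^2\xi^2)^{-1/2}$. Since no $c_j$ vanishes, the condition {\bf D} holds after decreasing $\theta$.

\subsection*{Periodic mollification}
We iterate the values $u(m-)$, starting from $u(0-)=\bar u$. If $\|u\|_{L^\infty}$ is small, then $\varrho*u$ is small in $C^6_b$. The system is symmetrizable, being strictly hyperbolic. It therefore has a classical solution $w$ on $0\le t\le1$ with datum $\varrho*u$, and $u\mapsto w$ is $C^1$ with values in $L^\infty$. Set
\[
\cS u:=w(1),\qquad \Phi(u):=\varrho_1*u+\int_0^1f(w(t))\,dt,\qquad \varrho_1(x):=\mathbf 1_{\{x>0\}}-\int_{-\infty}^x\varrho .
\]
The function $\varrho_1$ is bounded and compactly supported, and $\int\varrho_1=\int x\varrho=0$. Since $\partial_x(\varrho_1*u)=u-\varrho*u$, the condition {\bf B} holds.

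Let $X(t,x;x')$ be the matrix solution of
\[
\partial_tX+\partial_x(Df(w)X)=0,\qquad X(0,x;x')=\varrho(x-x')I .
\]
Then
\[
G_u(x,x')=X(1,x;x'),\qquad F_u(x,x')=\varrho_1(x-x')I+\int_0^1Df(w)X\,dt .
\]
By finite speed of propagation and energy estimates, $X$ is supported in $|x-x'|\le C$ and bounded in $H^3$. For two data $u$ and $\tilde u$, local energy estimates bound the $H^3$-norm of $w-\tilde w$ on this region by $C\int_{|x-x'|\le C'}|u-\tilde u|\,dx$. The $H^1$-estimate for $X-\tilde X$ then gives \eqref{eq:kernel}.

Finally, $\hat G_0(\xi)=\hat\varrho(\xi)e^{-i\xi\Lambda}$. As $\varrho$ is a probability density, $|\hat\varrho|$ has a nondegenerate maximum at $0$, is less than $1$ elsewhere, and tends to zero at infinity. This is the condition {\bf D}.

The bounds on $X$ hold at all intermediate times. Hence the $BV$ bound, the $L^1$-stability and the convergence also hold for the piecewise classical solution itself.

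\begin{thebibliography}{99}

\bibitem{Bi1} S. Bianchini, A note on singular limits to hyperbolic systems of conservation laws, Commun. Pure Appl. Anal. 2 (2003), 51--64; arXiv:math/0009012.

\bibitem{Bi2} S. Bianchini, BV solutions of the semidiscrete upwind scheme, Arch. Ration. Mech. Anal. 167 (2003), 1--81.

\bibitem{Bi3} S. Bianchini, Hyperbolic limit of the Jin--Xin relaxation model, Comm. Pure Appl. Math. 59 (2006), 688--753.

\bibitem{BB} S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, Ann. of Math. 161 (2005), 223--342.

\bibitem{Br} A. Bressan, One dimensional hyperbolic conservation laws: past and future, J. Hyperbolic Differ. Equ. 21 (2024); arXiv:2310.16707.

\bibitem{BD} A. Bressan, C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, Arch. Ration. Mech. Anal. 247 (2023), article 106.

\bibitem{BJB} A. Bressan, H. K. Jenssen, P. Baiti, An instability of the Godunov scheme, Comm. Pure Appl. Math. 59 (2006), 1604--1638.

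\bibitem{CZ} M. T. Chiri, M. Zhang, On backward Euler approximations for systems of conservation laws, preprint (2023), cvgmt paper 5361.

\bibitem{Cr} M. G. Crandall, The semigroup approach to first order quasilinear equations in several space variables, Israel J. Math. 12 (1972), 108--132.

\bibitem{CL} M. G. Crandall, T. M. Liggett, Generation of semi-groups of nonlinear transformations on general Banach spaces, Amer. J. Math. 93 (1971), 265--298.

\bibitem{DST} S. Demoulini, D. M. A. Stuart, A. E. Tzavaras, Construction of entropy solutions for one dimensional elastodynamics via time discretisation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 711--731.

\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, Comm. Pure Appl. Math. 18 (1965), 697--715.

\bibitem{HJ} B. Haspot, A. Jana, Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates, arXiv:2512.15620.

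\bibitem{Ka} T. Kato, Perturbation Theory for Linear Operators, Springer, Berlin, 1995.

\bibitem{Ma} A. S. Markus, Introduction to the Spectral Theory of Polynomial Operator Pencils, Amer. Math. Soc., Providence, 1988.

\bibitem{MN} C. Mascia, T. T. Nguyen, $L^p$-$L^q$ decay estimates for dissipative linear hyperbolic systems in 1D, J. Differential Equations 263 (2017), 6189--6230.

\end{thebibliography}
\end{document}
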